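\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\BB}{{\mathfrak B}}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\sa}{\sigma}
\newcommand{\vep}{\varepsilon}
\newcommand{\iy}{\infty}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\arcosh}{arcosh}
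\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Polynomial Approximation on Convex Bodies]
{Best Polynomial Approximation on Convex Bodies and
Trigonometric Approximation on Inscribed Ellipses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Best approximation, convex bodies, inscribed ellipses, direct and
inverse theorems, Markov--Bernstein type inequalities.}
\subjclass[2020]{Primary 41A10, 41A17, 41A63; Secondary 41A27, 32U35}

\begin{abstract}
Let $\Om\subset\R^m$ be an arbitrary convex body. Suppose that on every ellipse
inscribed in $\Om$ a continuous function is within $\de$ of a trigonometric
polynomial of degree $n$. We prove that on all of $\Om$ it is within
$C(m,\vep)\de$ of an algebraic polynomial of degree at most $(1+\vep)n$.
This fails for $\vep=0$. We also obtain matching direct and inverse theorems of
polynomial approximation in $L_p(\Om)$, $0<p\le\iy$, with constants independent
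of $\Om$.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}
\noindent
Ganzburg \cite{G} proved that at the center of a symmetric convex body, algebraic
polynomials satisfy asymptotically the same sharp Markov--Bernstein--Nikolskii
inequalities as trigonometric polynomials and entire functions of exponential
type. There are companion limit relations for errors of approximation
\cite[Remark 1.6]{G}. These results do not reach the boundary, where even the
order of the constants depends on the shape of the body \cite[Remark 1.7]{G}.
Here we prove a relation between algebraic and trigonometric approximation that
holds on the whole of every convex body, for every function and every degree.
\vspace{.12in}\\
\textbf{Notation.}
We write $z=x+iy$ for points of $\CC^m=\R^m+i\R^m$, and
$\la\cdot z:=\sum_j\la_jz_j$. The closed unit ball of $\R^m$ is $\BB$, and $|K|$
is the volume of $K\subset\R^m$. Throughout, $\Om\subset\R^m$ is a compact convex
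set with nonempty interior; no symmetry or smoothness is assumed. If $K$ is
compact and convex and $0\in K$, its polar is
$K^*:=\{\la\in\R^m:\la\cdot x\le1\text{ for all }x\in K\}$, and $K^{**}=K$.

For real $a\ge0$, let $\PP_{a,m}$ consist of the complex polynomials in $m$
variables of total degree at most $a$. Let $\TT_n$ consist of the univariate
trigonometric polynomials of degree at most $n$. We set
\[
E_a(f,\Om)_p:=\inf_{P\in\PP_{a,m}}\|f-P\|_{L_p(\Om)},\qquad
E_a(f,\Om):=E_a(f,\Om)_\iy,
\]
\[
\Delta^r(f;x,y):=\sum_{k=0}^r(-1)^k\binom rk f\Big(x+\frac kr(y-x)\Big).
\]
The letter $C$ denotes positive constants that may change from line to line.
They never depend on $\Om$, $n$, or $f$.

\begin{definition}\label{D1.1}
An \emph{ellipse inscribed in} $\Om$ is a map $\ga:\R\to\Om$ of the form
$\ga(\theta)=c+a\cos\theta+b\sin\theta$ with $a,b,c\in\R^m$. It may be
degenerate, and it need not touch the boundary. For $f\in C(\Om)$ we put
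\[
\E_n(f,\Om):=\sup_\ga\ \inf_{T\in\TT_n}\|f\circ\ga-T\|_{L_\iy(\R)},\qquad
\omega_r(f,\Om,t):=\sup_\ga\ \omega_r(f\circ\ga,t).
\]
Here $\ga$ runs over all inscribed ellipses, and $\omega_r(f\circ\ga,t)$ is the
classical uniform modulus of smoothness of a periodic function.
\end{definition}

For the integral metrics we use the distance
\[
\rho(x,y):=\max_\ell\big|\sqrt{\ell(x)}-\sqrt{\ell(y)}\big|,\qquad x,y\in\Om,
\]
where $\ell$ runs over the affine functions with $0\le\ell\le1$ on $\Om$.
With $B(x,t):=\{y\in\Om:\rho(x,y)\le t\}$, we define
\[
w_r(f,t)_p:=\left(\int_\Om\frac1{|B(x,t)|}\int_{B(x,t)}
|\Delta^r(f;x,y)|^p\,dy\,dx\right)^{1/p},\qquad 0<p<\iy.
\]
\textbf{Direct and Inverse Theorems.}
A main use of Markov--Bernstein inequalities is to describe the functions with a
given rate of polynomial approximation. On $[-1,1]$, the substitution
$x=\cos\theta$ turns uniform algebraic approximation into trigonometric
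approximation. Such a substitution is not available for a general domain, and the
multivariate problem has been solved for one class of domains at a time.

Ditzian and Totik \cite{DT} treated simple polytopes, Dai and Xu \cite{DX} the
ball, and Totik \cite{T1} all convex polytopes. For smooth domains, Totik
\cite{T2} settled the uniform case by means of moduli along segments and circles,
and Dai and Prymak \cite{DP1} settled the $L_p$ case on $C^2$-domains. The
constants in these theorems depend on the domain. Dubiner \cite{D} developed a
general theory, applicable to convex sets, in terms of an intrinsic metric and
local polynomial approximation.

Our main result supplies a replacement for $x=\cos\theta$ on every convex body.
It compares the errors of best approximation directly, with no modulus of
smoothness in between.
\vspace{.12in}\\
\textbf{Main Results and Remarks.}

\begin{theorem}\label{T1.2}
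For $m\in\N$ and $\vep>0$ there is a constant $C(m,\vep)$ such that for every
convex body $\Om\subset\R^m$, every $f\in C(\Om)$, and every integer $n\ge0$,
\begin{equation}\label{E1.1}
\frac{E_{(1+\vep)n}(f,\Om)}{C(m,\vep)}\le\E_n(f,\Om)\le E_n(f,\Om).
\end{equation}
\end{theorem}

\begin{corollary}\label{C1.3}
Let $f\in C(\Om)$ and $n,r\in\N$.\\
(a) With $C=C(m,r)$,
\[
E_n(f,\Om)\le C\omega_r(f,\Om,1/n),\qquad
\omega_r(f,\Om,1/n)\le\frac C{n^r}\sum_{k=0}^n(k+1)^{r-1}E_k(f,\Om).
\]
In particular, for $0<a<r$ we have $E_n(f,\Om)=O(n^{-a})$ if and only if
$\omega_r(f,\Om,t)=O(t^a)$.\\
(b) For every $a>0$,
$\limsup_{n\to\iy}E_n(f,\Om)^{1/n^a}=\limsup_{n\to\iy}\E_n(f,\Om)^{1/n^a}$.
\end{corollary}

\noindent
In Theorem \ref{T1.2} one can neither take $\vep=0$ nor replace ellipses by
segments.

\begin{theorem}\label{T1.4}
Let $\Om=\BB\subset\R^2$.\\
(a) There is no constant $C$ such that $E_n(f,\Om)\le C\E_n(f,\Om)$ for all $f$
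and $n$.\\
(b) If only the segments $\ga(\theta)=c+a\cos\theta$ are used in Definition
\ref{D1.1}, then the left inequality in \eqref{E1.1} fails for every $\vep>0$.
\end{theorem}

\noindent
The same tools give the counterpart of Corollary \ref{C1.3} (a) in $L_p$.

\begin{theorem}\label{T1.5}
Let $0<p<\iy$, $\tilde p:=\min\{1,p\}$, $f\in L_p(\Om)$, $r\in\N$, and $n\ge r$.
Then, with $C=C(m,r,p)$,
\begin{gather}
E_n(f,\Om)_p\le Cw_r(f,1/n)_p,\label{E1.2}\\
w_r(f,1/n)_p\le\frac C{n^r}\Big(\sum_{k=0}^n(k+1)^{r\tilde p-1}
E_k(f,\Om)_p^{\tilde p}\Big)^{1/\tilde p}.\label{E1.3}
\end{gather}
\end{theorem}

\begin{remark}\label{R1.6}
Sarantopoulos \cite{S} used inscribed ellipses to prove Bernstein type
inequalities. Burns, Levenberg, and Ma'u \cite{BLM} showed that complexified
inscribed ellipses determine the Siciak extremal function of a convex body; see
also \cite{BLMR}. Those results concern the size of polynomials, which is the
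inverse side of the theory. Theorem \ref{T1.2} shows that ellipses also govern the
existence of good approximants. The earlier direct theorems are not all contained
in ours: they use fewer curves, and \cite{T2,DP1} allow nonconvex smooth domains.
\end{remark}

\begin{remark}\label{R1.7}
The distance $\rho$, its doubling property, and the fast decreasing polynomials of
Lemma \ref{L2.3} (a) come from Dubiner \cite{D} and from the simplified treatment
by Dai and Prymak \cite{DP2}. We include proofs to obtain constants independent of
$\Om$. Averaged moduli like $w_r$ go back to K.~G.~Ivanov (see \cite{DP1}), and
Theorem \ref{T1.5} is close in spirit to \cite{D}. Lemma \ref{L2.6} follows the
$\db$ method of H\"ormander and Wermer \cite{HW} and Dyn'kin's pseudoanalytic
extension \cite{Dy}. The construction of such an extension from the restrictions
of $f$ to ellipses is the main new step, and it occupies Section \ref{S3}.
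\end{remark}

Section \ref{S2} contains the auxiliary results. Theorem \ref{T1.2} and Corollary
\ref{C1.3} are proved in Section \ref{S3}, and Theorems \ref{T1.4} and \ref{T1.5}
in Section \ref{S4}.

\section{Properties of Polynomials and Inscribed Ellipses}\label{S2}
\noindent
All our statements are affine invariant. By John's theorem we may assume that
\[
\BB\subseteq\Om\subseteq m\BB,\qquad\text{and hence}\qquad
m^{-1}\BB\subseteq\Om^*\subseteq\BB.
\]
We fix $\vep\in(0,1]$ and write $h:=1/n$. Constants may depend on $m$ and $\vep$,
and on $A,L,r,p$ where these occur. ``Large $n$'' means $n\ge n_0(m,\vep)$. We
first list the known results that we need.

\begin{lemma}\label{L2.1}
(a) \cite{DL} For a convex body $K\subset\R^m$ and $0<p\le\iy$,
\[
E_{r-1}(f,K)_p\le C(m,r,p)\sup_{v\in\R^m}
\|\Delta^r(f;\cdot,\cdot+v)\|_{L_p(K\cap(K-v))},
\]
where $f\in L_p(K)$, and $f\in C(K)$ if $p=\iy$.\\
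(b) \cite{NS} A function on the sphere $S^m$ with Lipschitz constant $1$ is
uniformly within $C(m)/N$ of a spherical polynomial of degree at most $N$.\\
(c) \cite{B} The function
$\arcosh(|\zeta_1|+\dots+|\zeta_k|+|1-\zeta_1-\dots-\zeta_k|)$ is
plurisubharmonic on $\CC^k$. (It is the extremal function of the simplex.)\\
(d) \cite[Theorem 4.4.2]{H1} Let $\varphi$ be plurisubharmonic on $\CC^m$, and let
$G$ be a $\db$-closed $(0,1)$-form with $\int|G|^2e^{-\varphi}<\iy$. Then
$\db u=G$ has a solution with
$\int|u|^2e^{-\varphi}(1+|\zeta|^2)^{-2}\le\int|G|^2e^{-\varphi}$.\\
(e) \cite{HW} If $u$ is smooth on a Euclidean ball $U\subset\CC^m$ with center
$\zeta$ and radius $R$, then
$|u(\zeta)|\le C(m)(R^{-m}\|u\|_{L_2(U)}+R\sup_U|\db u|)$.\\
(f) \cite[Theorem 1.4.10]{H2} Let $\|\cdot\|_z$, $z\in\CC^m$, be norms on $\CC^m$
such that $\|w-z\|_z<1$ implies $\|\cdot\|_w\le2\|\cdot\|_z$. Then there are points
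$z_j$ and a locally finite smooth partition of unity $\chi_j\ge0$ with
$\supp\chi_j\subset\{z:\|z-z_j\|_{z_j}<1\}$. At most $C(m)$ of the supports have a
common point, and $|\partial_v\chi_j(z)|\le C(m)\|v\|_z$.
\end{lemma}

Next we discuss the distance $\rho$. Note that $\rho\le1$.

\begin{lemma}\label{L2.2}
The balls $B(x,t)$ are convex. For $R\ge1$,
\begin{equation}\label{E2.1}
B(x,Rt)\subseteq x+R^2(B(x,t)-x),\qquad |B(x,Rt)|\le R^{2m}|B(x,t)|,
\end{equation}
and a $t$-separated subset of $B(x,Rt)$ has at most $CR^{2m}$ points.
\end{lemma}
\begin{proof}
A ball is an intersection of $\Om$ with slabs. Let $a,b\ge0$, $0\le\theta\le1$, and
$c:=((1-\theta)a^2+\theta b^2)^{1/2}$. Then $|c-a|(a+c)=\theta|b-a|(a+b)$ and
$a+c\ge\sqrt\theta(a+b)$. Hence
$\rho(x,x+\theta(y-x))\le\sqrt\theta\,\rho(x,y)$, which gives \eqref{E2.1}. For the
last claim, the balls $B(y,t/3)$ around the points $y$ of the subset are disjoint
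and lie in $B(x,2Rt)\subseteq B(y,3Rt)$. It remains to compare volumes.
\end{proof}

\begin{lemma}\label{L2.3}
Let $A>0$ and $0<t\le1$.\\
(a) For each $y\in\Om$ there is $q\in\PP_{C/t,m}$ such that for $x\in\Om$,
\[
0\le q(x)\le1,\qquad 1-C(\rho(x,y)/t)^2\le q(x)\le C(1+\rho(x,y)/t)^{-A}.
\]
(b) Let $Y$ be a maximal $t$-separated subset of $\Om$. There are
$\phi_y\in\PP_{\vep/(2t),m}$, $y\in Y$, such that for $x\in\Om$,
\[
\phi_y(x)\ge0,\qquad\sum_{y\in Y}\phi_y(x)=1,\qquad
\sum_{y\in Y}\phi_y(x)(1+\rho(x,y)/t)^A\le C.
\]
\end{lemma}
\begin{proof}
(a) For odd $k$, let $H_k(u):=(2T_k(u/2)/(ku))^2$, where $T_k$ is the Chebyshev
polynomial. This is an even polynomial, and on $[-2,2]$ it satisfies
$1-k^2u^2\le H_k(u)\le\min\{1,4/(ku)^2\}$. For $\ell$ as in the definition of
$\rho$, put
\[
q_{\ell,k}(x):=1-\prod_{\pm}
\Big(1-H_k\big(\sqrt{\ell(x)}\pm\sqrt{\ell(y)}\big)\Big).
\]
This expression is even in $\sqrt{\ell(x)}$, so $q_{\ell,k}\in\PP_{2k,m}$. With
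$D_\ell(x):=|\sqrt{\ell(x)}-\sqrt{\ell(y)}|$, we have $0\le q_{\ell,k}\le1$ and
$1-k^2D_\ell^2\le q_{\ell,k}\le8/(kD_\ell)^2$ on $\Om$.

For $0<s\le1$, take a maximal $s/2$-separated subset $\{y_j\}$ of
$\{x:\rho(x,y)=s\}$. It has at most $C$ points. Choose $\ell_j$ with
$D_{\ell_j}(y_j)=s$ and an odd $k\in[8/s,10/s]$, and set
$q_s:=\prod_jq_{\ell_j,k}$.

If $\rho(x,y)\ge s$, the segment $[y,x]$ contains a point $x'$ with $\rho(x',y)=s$.
Affine functions are monotone on this segment, so
$D_{\ell_j}(x)\ge D_{\ell_j}(x')\ge s/2$ for some $j$. Thus $q_s(x)\le1/2$. Also,
$1-q_s\le C(\rho(\cdot,y)/s)^2$ on $\Om$. The product of $q_s^{\lceil A\rceil}$
over $s=2^it\le1$, $i\ge0$, has the required properties.

(b) Let $s_i:=2^is_0$, where $s_0\ge t$ will be chosen below. Let $I\ge0$ be the
least integer with $s_I\ge1$. For $i<I$, let $q_{i,y}$ be the polynomial from (a)
for the scale $s_i$ and the exponent $A+2m+1$. There is $c=c(m,A)>0$ such that
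$q_{i,y}\ge1/2$ on $B(y,cs_i)$. Summing over a maximal $cs_i$-separated set $Y_i$
and using Lemma \ref{L2.2}, we obtain
\[
\frac12\le S_i:=\sum_{y\in Y_i}q_{i,y}
\le\sum_{y\in Y_i}q_{i,y}\,(1+\rho(\cdot,y)/s_i)^A\le M=M(m,A).
\]
Choose $k=k(m,A)$ so that $R_i:=(1-S_i/M)^k\le2^{-A-1}$ on $\Om$. Then
\[
1=\sum_{i<I}\ \sum_{y\in Y_i}R_0\cdots R_{i-1}\,\frac{1-R_i}{S_i}\,q_{i,y}
+R_0\cdots R_{I-1}.
\]
Every term is a polynomial of degree at most $C\sum_i1/s_i\le C_1/s_0$ and is
nonnegative on $\Om$. We may assume $C_1\ge1$, and we take $s_0:=2C_1t/\vep$.

Attach each term of the double sum to its point $y$, and the last term to an
arbitrary point $y$. If the terms are multiplied by $(1+\rho(\cdot,y)/s_0)^A$, their
sum is at most $2M\sum_i2^{-i}+2^A$. Finally, move each attached point to a nearest
point of $Y$ and collect the terms.
\end{proof}

We now pass to $\CC^m$. For $\la\in\R^m$, let $\al_\la(z)$ and $\be_\la(z)$ be the
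absolute values of the real and imaginary parts of $\sqrt{1-\la\cdot z}$. Thus
\begin{equation}\label{E2.2}
\al_\la^2+\be_\la^2=|1-\la\cdot z|,\qquad
\al_\la^2-\be_\la^2=1-\la\cdot x,\qquad 2\al_\la\be_\la=|\la\cdot y|.
\end{equation}
We introduce norms on $\CC^m$, depending on $n$, by
\[
d_\la(z):=\big(|1-\la\cdot z|+h^2\big)^{1/2},\qquad
\|v\|_z:=\max_{\la\in\Om^*}\frac{|\la\cdot v|}{h\,d_\la(z)}.
\]
Let $\mathcal M$ be the set of finitely supported probability measures on $\Om^*$
with barycenter $0$. We put
\[
s(z):=\sup_{\mu\in\mathcal M}\Big(\int\be_\la(z)^2\,d\mu(\la)\Big)^{1/2},\qquad
g(z):=2\arsinh s(z).
\]

\begin{lemma}\label{L2.4}
(a) The function $g$ is continuous and plurisubharmonic, vanishes on $\Om$, and
satisfies $g(z)\le\log(2+2|z|)$. Moreover, $\be_\la(z)\le\sqrt{m+1}\,s(z)$ for
$\la\in\Om^*$.\\
(b) For all $v,w,z\in\CC^m$, $\|v\|_w\le(1+\|w-z\|_z)\|v\|_z$.\\
(c) Let $\|w-z\|_z\le1$ and $\la\in\Om^*$. Then the values at $w$ and at $z$ differ
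by at most $2h$ for each of $\al_\la$, $\be_\la$, $s$, and by at most $4h$ for
$g$.\\
(d) For $x,y\in\Om$, $\|x-y\|_y\le Cn\rho(x,y)(1+n\rho(x,y))$.
\end{lemma}
\begin{proof}
(a) For $\mu\in\mathcal M$, \eqref{E2.2} gives
\begin{equation}\label{E2.3}
\int\al_\la^2\,d\mu=1+\int\be_\la^2\,d\mu.
\end{equation}
Hence $\cosh g=1+2s^2=\sup_\mu\int|1-\la\cdot z|\,d\mu$. This function is convex,
equals $1$ on $\Om$, and is at most $1+|z|$. The affine functions
$\mu(\{\la\})(1-\la\cdot z)$ add up to $1$. By Lemma \ref{L2.1} (c), $g$ is
therefore a continuous supremum of plurisubharmonic functions. For the last claim,
take the measure with masses $1/(m+1)$ at $\la$ and $m/(m+1)$ at $-\la/m$.

(b) Let $R:=\|w-z\|_z$. Then $|d_\la(w)^2-d_\la(z)^2|\le Rh\,d_\la(z)$, so
$d_\la(z)\le d_\la(w)+Rh\le(1+R)d_\la(w)$.

(c) Choose square roots $u,u'$ of $1-\la\cdot z$ and $1-\la\cdot w$ so that
$D:=|u-u'|\le|u+u'|$. Then $|u|\le|u+u'|$ and $D|u+u'|\le h(|u|+h)$. Thus
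$D^2\le hD+h^2$, and so $D\le2h$. The claims for $s$ and $g$ follow by Minkowski's
inequality.

(d) For $\la\in\Om^*$ we have $0\le1-\la\cdot x\le m+1$ on $\Om$. Hence
$D:=|\al_\la(x)-\al_\la(y)|\le\sqrt{m+1}\,\rho(x,y)$, and
$|\la\cdot(x-y)|\le D(2\al_\la(y)+D)$.
\end{proof}

Given $z=x+iy$, $c\in\R^m$, and $\sa>0$, we set
\begin{equation}\label{E2.4}
\tau:=2\arsinh\sa,\qquad
\ga(\theta):=c+\frac{x-c}{\cosh\tau}\cos\theta+\frac y{\sinh\tau}\sin\theta,
\end{equation}
so that $\ga(i\tau)=z$. We shall use the classical bound
$|T(i\tau)|\le e^{N\tau}\|T\|_{L_\iy(\R)}$ for $T\in\TT_N$.

\begin{lemma}\label{L2.5}
(a) Let $\la\in\R^m$ and $M:=1-\la\cdot c$. Suppose that
\[
\eta:=2M-\frac{\al_\la(z)^2}{1+\sa^2}-\frac{\be_\la(z)^2}{\sa^2}\ge0.
\]
Then $M>0$, and for all real $\theta$,
\[
1-\la\cdot\ga(\theta)\ge\frac{\eta\,(\al_\la(z)^2+\eta\sa^2)}{8M(1+\sa^2)}.
\]
(b) Let $K_1,K_2$ be compact convex sets containing $0$. If $\be_\la(z)\le\sa$ for
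all $\la\in K_1^*\cup K_2^*$, then
$|P(z)|\le e^{2N\arsinh\sa}\max_{K_1\cap K_2}|P|$ for every $P\in\PP_{N,m}$.
\end{lemma}
\begin{proof}
(a) Clearly $M\ge0$. We have $1-\la\cdot\ga(\theta)=M+M_1\cos\theta+M_2\sin\theta$,
where, by \eqref{E2.2},
\[
M_1=\frac{\al_\la^2-\be_\la^2-M}{1+2\sa^2},\qquad
M_2^2=\frac{\al_\la^2\be_\la^2}{\sa^2(1+\sa^2)}.
\]
If $M=0$, then $\al_\la=\be_\la=0$ and $\la\cdot\ga\equiv1$. We exclude this trivial
case from the statement; it does not arise below. Expanding both sides, one checks
that
\[
(1+2\sa^2)^2(M^2-M_1^2-M_2^2)
=\eta\big((1+\sa^2)(2M\sa^2+\al_\la^2)+\sa^2\be_\la^2\big).
\]
The minimum of $1-\la\cdot\ga$ is $M-\sqrt{M_1^2+M_2^2}$, which is therefore at
least $(M^2-M_1^2-M_2^2)/(2M)$. Now use $2M\ge\eta$ and $1+2\sa^2\le2(1+\sa^2)$.

(b) Take $c:=x/(2+2\sa^2)$. For $\la\in K_1^*\cup K_2^*$, \eqref{E2.2} gives
$2M\ge1$ and
\[
\eta=2-\frac{1+\be_\la^2}{1+\sa^2}-\frac{\be_\la^2}{\sa^2}\ge0.
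\]
By (a), the ellipse $\ga$ lies in $K_1\cap K_2$. It remains to note that
$P\circ\ga\in\TT_N$.
\end{proof}

The next lemma produces a polynomial from an almost holomorphic function. For
$v\in\CC^m$ we write $\db_v:=\sum_k\bar v_k\,\partial/\partial\bar z_k$.

\begin{lemma}\label{L2.6}
Let $L\ge1$, and let $n$ be large. Suppose that $\Phi\in C^\iy(\CC^m)$, that
$\Phi e^{-Lng}$ is bounded, and that
\[
|\db_v\Phi(z)|\le\de\,e^{Lng(z)}\|v\|_z,\qquad z,v\in\CC^m.
\]
Then $E_{(L+\vep)n}(\Phi,\Om)\le C\de$.
\end{lemma}
\begin{proof}
Fix $y\in\Om$. Choose complex affine coordinates $\zeta=\zeta(z)$ such that
$|\zeta|\le\|z-y\|_y\le C(m)|\zeta|$. By Lemma \ref{L2.4} (b), in these coordinates
$|\db\Phi|\le C\de e^{Lng}(1+|\zeta|)$. We apply Lemma \ref{L2.1} (d) with
$\varphi=2Lng+(m+2)\log(1+|\zeta|^2)$. This gives $u$ such that $P_y:=\Phi-u$ is
entire and
\[
\int_{\CC^m}|u|^2e^{-2Lng}(1+|\zeta|^2)^{-m-4}\le C\de^2.
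\]
For a small $c(m)>0$, the Euclidean ball of radius $c(m)/(1+|\zeta|)$ around
$\zeta(z)$ lies in $\{w:\|w-z\|_z\le1\}$. There $ng$ differs from $ng(z)$ by at
most $4$. By Lemma \ref{L2.1} (e),
\[
|u|\le C\de e^{Lng}(1+|\zeta|)^{2m+4}.
\]
Since $g(z)\le\log(2+2|z|)$, Liouville's theorem shows that
$P_y\in\PP_{Ln+2m+4,m}$. By Lemma \ref{L2.4} (d),
\[
|\Phi(x)-P_y(x)|\le C\de(1+n\rho(x,y))^{4m+8},\qquad x\in\Om.
\]
Take $Y$ and $\phi_y$ from Lemma \ref{L2.3} (b) with $t=h$ and $A=4m+8$. The
polynomial $\sum_{y\in Y}\phi_yP_y$ is within $C\de$ of $\Phi$ on $\Om$. Its degree
is at most $Ln+2m+4+\vep n/2\le(L+\vep)n$.
\end{proof}

Fix a smooth even function $\psi$ that equals $1$ on $[-1-\vep/2,1+\vep/2]$ and
vanishes outside $[-1-\vep,1+\vep]$. Let
$K_n(\omega):=(2\pi)^{-1}\sum_k\psi(k/n)e^{ik\omega}$. For large $n$,
\begin{gather}
\int_{-\pi}^\pi T(\theta)K_n(\omega-\theta)\,d\theta=T(\omega),
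\qquad T\in\TT_{n+1},\quad\omega\in\CC,\label{E2.5}\\
|K_n(\omega)|\le Cn\,e^{(1+\vep)n|\operatorname{Im}\omega|}(1+n|\omega|)^{-4},
\qquad|\operatorname{Re}\omega|\le\pi.\label{E2.6}
\end{gather}
Estimate \eqref{E2.6} follows from Poisson summation and the Paley--Wiener bound
for the Fourier transform of $\psi$. The last lemma of this section is a crude form
of Theorem \ref{T1.2} for ellipsoids.

\begin{lemma}\label{L2.7}
If $S\subset\R^m$ is a solid ellipsoid, $f\in C(S)$, and $n$ is large, then
$E_{Cn}(f,S)\le C\E_n(f,S)$.
\end{lemma}
\begin{proof}
We may take $S=\BB$. Put $\de:=\E_n(f,S)$ and $F(u):=f(u_1,\dots,u_m)$ for
$u\in S^m\subset\R^{m+1}$. All norms below are uniform norms on $S^m$, and $\Pi_N$
is the space of spherical polynomials of degree at most $N$.

Let $\mathcal A_\theta G(u)$ be the mean of $G(u\cos\theta+w\sin\theta)$ over the
unit vectors $w\perp u$, and let
$J:=\int_{-\pi}^\pi K_n(\theta)\mathcal A_\theta\,d\theta$. Spherical harmonics are
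eigenfunctions of $\mathcal A_\theta$, so $J\Pi_N\subseteq\Pi_N$. Great circles
project onto ellipses inscribed in $\BB$. Hence $\|F-JF\|\le C\de$ by \eqref{E2.5}
and \eqref{E2.6}.

For small $\eta>0$, take a smooth even function $0\le\chi\le1$ that equals $1$ for
$\eta\le|t|\le1/\eta$ and is supported in $\eta/2\le|t|\le2/\eta$. Let $n\ge2/\eta$,
and define $J'$ like $J$ with the kernel $K_n(\theta)\chi(n\theta)$. By
\eqref{E2.6}, $\|J-J'\|\le C\eta$.

The operator $J'$ is the spherical convolution with
$c_mK_n(\theta)\chi(n\theta)\sin^{1-m}\theta$, where $\theta$ is the geodesic
distance. This kernel has Lipschitz constant at most $C(\eta)n^{m+1}$, and its
support has measure at most $C(\eta)n^{-m}$. So $J'G$ has Lipschitz constant at most
$C(\eta)n\|G\|$. By Lemma \ref{L2.1} (b), for a suitable $\eta$ and $N=Cn$,
\[
\dist(JG,\Pi_N)\le(C\eta+C(\eta)n/N)\|G\|\le\|G\|/2,\qquad G\in C(S^m).
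\]
Let $Q\in\Pi_N$ be a best approximant to $F$. Since $JQ\in\Pi_N$,
\[
\|F-Q\|\le C\de+\dist(J(F-Q),\Pi_N)\le C\de+\|F-Q\|/2.
\]
Thus $\|F-Q\|\le C\de$. The part of $Q$ that is even in $u_{m+1}$ satisfies the same
bound, and on $S^m$ it is a polynomial of degree at most $N$ in $u_1,\dots,u_m$.
\end{proof}

\section{Proofs of Theorem \ref{T1.2} and Corollary \ref{C1.3}}\label{S3}
\noindent
\emph{Proof of Theorem \ref{T1.2}.}
The right inequality in \eqref{E1.1} holds because $P\circ\ga\in\TT_n$ for
$P\in\PP_{n,m}$. To prove the left one, put $\de:=\E_n(f,\Om)$.

Using degenerate ellipses, we see that on every segment in $\Om$ the function $f$ is
within $\de$ of an algebraic polynomial of degree at most $n$. Hence
$|\Delta^{n+1}(f;x,y)|\le2^{n+1}\de$, and Lemma \ref{L2.1} (a) gives
$E_n(f,\Om)\le C(m,n)\de$. We may therefore assume that $n$ is large.

By Lemma \ref{L2.4} (b), our norms satisfy the hypothesis of Lemma \ref{L2.1} (f).
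Let $z_j$ and $\chi_j$ be as in that statement. In Step 1 we approximate $f$ by a
polynomial of degree $Cn$. In Steps 2 and 3 we lower the degree.
\vspace{.1in}\\
\textbf{Step 1: the estimate $E_{Cn}(f,\Om)\le C\de$.}
For an interior point $e$ of $\Om$, consider the symmetric convex body
\[
Y_e:=\{v\in\R^m:(\la\cdot v)^2\le1-\la\cdot e\text{ for all }\la\in\Om^*\}.
\]
By John's theorem, there is a matrix $W$ with
$W\BB\subseteq Y_e\subseteq\sqrt m\,W\BB$. The solid ellipsoid
\[
S_e:=\{(1+u_0)e/2+Wu:\ u_0\in\R,\ u\in\R^m,\ u_0^2+|u|^2\le1\}
\]
contains $0$ and $e$. Its support function is
$\la\cdot e/2+((\la\cdot e)^2/4+|W^T\la|^2)^{1/2}$. Therefore
\[
S_e^*=\{\la:|W^T\la|^2\le1-\la\cdot e\}\supseteq\Om^*,
\]
and so $S_e\subseteq\Om$. By Lemma \ref{L2.7}, there is $P_e\in\PP_{Cn,m}$ with
$|f-P_e|\le C\de$ on $S_e$.

We claim that for $w\in\CC^m$,
\begin{equation}\label{E3.1}
\sup_{\la\in S_e^*}\be_\la(w)\le\sqrt{2m}\,R,\qquad\text{where}\quad
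R:=\max_{\la\in\Om^*}\frac{|\la\cdot(w-e)|}{\sqrt{1-\la\cdot e}}.
\end{equation}
Indeed, the real and imaginary parts of $w-e$ lie in $RY_e$. Let $\la\in S_e^*$ and
$a:=\sqrt{1-\la\cdot e}$. Then
$|\la\cdot(w-e)|\le\sqrt{2m}\,R|W^T\la|\le\sqrt{2m}\,Ra$. Let $u$ be a square root of
$1-\la\cdot w$ with $\operatorname{Re}u\ge0$. Since $|u^2-a^2|\le\sqrt{2m}\,Ra$ and
$|u+a|\ge a$, we get $\be_\la(w)\le|u-a|\le\sqrt{2m}\,R$.

For $z=x+iy$, put
\[
t:=\sqrt{m+1}\,s(z)+h,\qquad e=e(z):=\frac x{1+2t^2}.
\]
Let $\la\in\Om^*$. By Lemma \ref{L2.4} (a), $\be_\la(z)^2+h^2\le t^2$. So
\eqref{E2.2} gives
\[
(1+2t^2)(1-\la\cdot e)=2t^2+\al_\la(z)^2-\be_\la(z)^2
\ge\al_\la(z)^2+t^2\ge d_\la(z)^2.
\]
In particular, $e$ is an interior point of $\Om$, and $|\la\cdot e|\le m$. Since
$z-e=2t^2e+iy$, for $\|w-z\|_z\le1$ we obtain
\[
|\la\cdot(w-e)|\le h\,d_\la(z)+2mt^2+2t\al_\la(z)\le Ct(1+t)\sqrt{1-\la\cdot e}.
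\]
Now \eqref{E3.1} and Lemma \ref{L2.4} (c) give
\begin{equation}\label{E3.2}
\be_\la(w)\le\sa_0(w):=C(s(w)+h)(1+s(w)),\qquad
\la\in S_{e(z_j)}^*,\quad w\in\supp\chi_j.
\end{equation}
Considering the cases $s\le1$ and $s>1$ separately, we see that
$\arsinh\sa_0\le C(g+h)$.

Write $P_j:=P_{e(z_j)}$, and define $\Phi_0:=\sum_j\chi_jP_j$. On
$S_{e(z_j)}\cap S_{e(z_k)}$ we have $|P_j-P_k|\le C\de$. By \eqref{E3.2} and Lemma
\ref{L2.5} (b), there is $L=L(m,\vep)\ge1$ such that
\[
|P_j-P_k|\le C\de e^{Lng},\qquad|P_j|\le C\|f\|_{L_\iy(\Om)}e^{Lng}
\qquad\text{on }\supp\chi_j\cap\supp\chi_k.
\]
Since $\db_v\Phi_0=\sum_j(P_j-P_k)\db_v\chi_j$ for any $k$, Lemma \ref{L2.6} gives
$E_{Cn}(\Phi_0,\Om)\le C\de$.

Let $x\in\supp\chi_j$ be an interior point of $\Om$. Since $x\in S_x$, we have
$|f(x)-P_x(x)|\le C\de$, and $\be_\la(x)=0$ for $\la\in S_x^*$. Lemma \ref{L2.5}
(b), applied to $S_x$ and $S_{e(z_j)}$, gives $|P_x(x)-P_j(x)|\le C\de$. Hence
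$|f-\Phi_0|\le C\de$ in the interior of $\Om$, and by continuity on $\Om$.

We conclude that there is a polynomial $P$ such that
\begin{equation}\label{E3.3}
P\in\PP_{N,m},\quad n\le N\le Cn,\qquad\|f-P\|_{L_\iy(\Om)}\le C\de,\qquad
\E_n(P,\Om)\le C\de.
\end{equation}
\textbf{Step 2: a smooth family of nearly extremal ellipses.}
Let $\sa_j:=(1+\vep)(s(z_j)+2h)$, and
\[
\Psi_j(\la):=\frac{(\al_\la(z_j)+2h)^2}{1+\sa_j^2}
+\frac{(\be_\la(z_j)+2h)^2}{\sa_j^2},\qquad\la\in\Om^*.
\]
By \eqref{E2.3} and Minkowski's inequality, for $\mu\in\mathcal M$ and
$n\ge32/\vep$,
\[
\int\Psi_j\,d\mu\le(1+2h)^2+(1+\vep)^{-2}\le2-\vep/2.
\]
So the least concave majorant of $\Psi_j$ on $\Om^*$ is at most $2-\vep/2$ at the
interior point $0$. A supporting affine function at $0$ yields $c_j\in\R^m$ with
\[
\Psi_j(\la)\le2(1-\la\cdot c_j)-\vep/2,\qquad\la\in\Om^*.
\]
In particular, $c_j\in\Om$. We define the smooth functions
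\[
c(z):=\sum_j\chi_j(z)c_j,\qquad\sa(z):=\Big(\sum_j\chi_j(z)\sa_j^2\Big)^{1/2}.
\]
Let $\tau=\tau(z)$ and $\ga_z(\theta)=c+a\cos\theta+b\sin\theta$ be given by
\eqref{E2.4}.

By Lemma \ref{L2.4} (c), $\max\{s(z),2h\}\le\sa_j\le(1+\vep)(s(z)+4h)$ on
$\supp\chi_j$. The same bounds hold for $\sa(z)$. Since $\arsinh$ is concave on
$[0,\iy)$,
\begin{equation}\label{E3.4}
\tau(z)\le(1+\vep)g(z)+16h.
\end{equation}
Next, Lemma \ref{L2.4} (c) and convexity with respect to $\sa^2$ give
\[
\frac{\al_\la(z)^2}{1+\sa^2}+\frac{\be_\la(z)^2}{\sa^2}
\le\sum_j\chi_j(z)\Psi_j(\la)\le2(1-\la\cdot c)-\frac\vep2.
\]
Thus Lemma \ref{L2.5} (a) applies with $\eta\ge\vep/2$ and $\vep/4\le M\le m+1$. It
shows that for $\la\in\Om^*$ and real $\theta$,
\begin{equation}\label{E3.5}
1-\la\cdot\ga_z(\theta)\ge\frac{D_\la^2}C,\qquad
D_\la:=\Big(\frac{\al_\la(z)^2+\sa^2}{1+\sa^2}\Big)^{1/2}.
\end{equation}
So $\ga_z$ is inscribed in $\Om$. Consequently $|a|\le m$ and $D_\la\le C$. Using
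$\be_\la\le C\sa$ and $2h\le\sa$, we also have
\begin{equation}\label{E3.6}
h\le\tanh(\tau/2)=\frac\sa{\sqrt{1+\sa^2}}\le D_\la,\qquad
d_\la(z)\le C\sqrt{1+\sa^2}\,D_\la.
\end{equation}

Fix $z$ and $v$ with $\|v\|_z\le1$. A dot will denote $\db_v$ at the point $z$. Put
\[
v_1:=\dot a+i\dot\tau b,\qquad v_2:=\dot b-i\dot\tau a.
\]
We claim that
\begin{equation}\label{E3.7}
h|\la\cdot v_1|+|\la\cdot v_2|\le CD_\la,\qquad\la\in\Om^*.
\end{equation}
Lemma \ref{L2.1} (f) gives $|\dot c|\le C$ and $|\dot\sa|\le C\sa$, whence
$|\dot\tau|\le C\tanh(\tau/2)$. Also, $\dot x=\bar v/2$ and $\dot y=i\bar v/2$.
Recall that $\cosh\tau\ge\sinh\tau=2\sa\sqrt{1+\sa^2}$. By \eqref{E2.2} and
\eqref{E3.6},
\[
\frac{|\la\cdot\dot x|}{\cosh\tau}\le\frac{|\la\cdot\dot y|}{\sinh\tau}
\le\frac{h\,d_\la(z)}{\sinh\tau}\le CD_\la,\qquad
|\la\cdot b|=\frac{2\al_\la\be_\la}{\sinh\tau}\le CD_\la.
\]
Since
\[
\dot a=\frac{\dot x-\dot c}{\cosh\tau}-a\dot\tau\tanh\tau,\qquad
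\dot b=\frac{\dot y}{\sinh\tau}-b\dot\tau\coth\tau,
\]
we get $|\la\cdot v_1|\le C$ and $|\la\cdot v_2|\le CD_\la$. As $h\le D_\la$, this
proves \eqref{E3.7}.
\vspace{.1in}\\
\textbf{Step 3: an almost holomorphic function with nearly optimal growth.}
With $P$ from \eqref{E3.3}, define
\[
\Phi(z):=\int_{-\pi}^\pi P(\ga_z(\theta))K_n(i\tau(z)-\theta)\,d\theta,
\qquad L:=(1+\vep)(1+2\vep).
\]
This function is smooth, and $\Phi e^{-Lng}$ is bounded by \eqref{E2.6} and
\eqref{E3.4}.

Let $x\in\Om$, so that $\tau(x)\le16h$. By \eqref{E3.3}, $P\circ\ga_x=T+R$, where
$T\in\TT_n$, $R\in\TT_N$, and $|R|\le C\de$ on $\R$. Since $\ga_x(i\tau)=x$,
\eqref{E2.5} and \eqref{E2.6} give
\begin{equation}\label{E3.8}
|P(x)-\Phi(x)|
=\Big|R(i\tau)-\int_{-\pi}^\pi R(\theta)K_n(i\tau-\theta)\,d\theta\Big|\le C\de.
\end{equation}

It remains to estimate $\dot\Phi$. We differentiate under the integral sign and
integrate by parts in the term that contains $K_n'$. This gives
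\[
\dot\Phi=\int_{-\pi}^\pi\nabla P(\ga_z(\theta))\cdot\xi(\theta)\,
K_n(i\tau-\theta)\,d\theta,
\]
where $\xi:=\dot\ga_z+i\dot\tau\ga_z'=\dot c+v_1\cos\theta+v_2\sin\theta$. Applying
$\db_v$ to the identity $\ga_z(i\tau(z))=z$, we find that $\xi(i\tau)=0$. Therefore
\begin{equation}\label{E3.9}
\dot\Phi=\sum_{l=1}^2\int_{-\pi}^\pi\nabla P(\ga_z(\theta))\cdot v_l\,
k_l(\theta)\,d\theta,
\end{equation}
where
\[
k_1(\theta):=(\cos\theta-\cosh\tau)K_n(i\tau-\theta),\qquad
k_2(\theta):=(\sin\theta-i\sinh\tau)K_n(i\tau-\theta).
\]
The first factors of $k_1$ and $k_2$ belong to $\TT_1$ and vanish at
$\theta=i\tau$. By \eqref{E2.5}, $\int_{-\pi}^\pi Tk_l=0$ for all $T\in\TT_n$. These
factors are bounded by $Ce^\tau|i\tau-\theta|^2$ and $Ce^\tau|i\tau-\theta|$,
respectively. Hence \eqref{E2.6}, \eqref{E3.4}, and $\vep n\ge1$ give
\begin{equation}\label{E3.10}
\|k_1\|_{L_1(-\pi,\pi)}\le Ch^2e^{Lng(z)},\qquad
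\|k_2\|_{L_1(-\pi,\pi)}\le Che^{Lng(z)}.
\end{equation}

Suppose that $u\in\R^m$ satisfies $(\la\cdot u)^2\le1-\la\cdot\ga_z(\theta)$ for all
$\la\in\Om^*$ and all real $\theta$. Then for each real $\phi$ the ellipse
\[
\ga^\phi:=\cos^2(\phi/2)\,\ga_z+u\sin\phi
\]
is inscribed in $\Om$, because
$1-\la\cdot\ga^\phi\ge(\sin(\phi/2)-(\la\cdot u)\cos(\phi/2))^2$. The function
$\phi\mapsto\int_{-\pi}^\pi P(\ga^\phi(\theta))k_l(\theta)\,d\theta$ belongs to
$\TT_N$. Since $k_l$ annihilates $\TT_n$, this function is bounded by
$\E_n(P,\Om)\|k_l\|_{L_1(-\pi,\pi)}$. Bernstein's inequality at $\phi=0$ yields
\[
\Big|\int_{-\pi}^\pi\nabla P(\ga_z(\theta))\cdot u\,k_l(\theta)\,d\theta\Big|
\le Cn\de\|k_l\|_{L_1(-\pi,\pi)}.
\]
By \eqref{E3.5} and \eqref{E3.7}, we may take for $u$ the real and imaginary parts
of $hv_1/C$ and of $v_2/C$. Together with \eqref{E3.9} and \eqref{E3.10}, this gives
\[
|\db_v\Phi(z)|\le C\de e^{Lng(z)}\qquad\text{whenever }\|v\|_z\le1.
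\]
Since $L+\vep\le1+6\vep$, Lemma \ref{L2.6}, \eqref{E3.8}, and \eqref{E3.3} imply
$E_{(1+6\vep)n}(f,\Om)\le C\de$. Replacing $\vep$ by $\vep/6$ completes the proof.
\hfill$\Box$\vspace{.1in}\\
\emph{Proof of Corollary \ref{C1.3}.}
(a) Theorem \ref{T1.2} with $\vep=1$ gives
$E_n(f,\Om)\le C\E_{\lfloor n/2\rfloor}(f,\Om)$, and we also have
$\E_k(f,\Om)\le E_k(f,\Om)$. Now apply the classical direct and inverse theorems of
trigonometric approximation \cite[Ch.~7]{DeL} to each $f\circ\ga$.

(b) Use \eqref{E1.1} with $n$ replaced by $\lfloor n/(1+\vep)\rfloor$, and then let
$\vep\to0$.
\hfill$\Box$

\section{Proofs of Theorems \ref{T1.4} and \ref{T1.5}}\label{S4}
\noindent
\emph{Proof of Theorem \ref{T1.4}.}
(a) Fix an integer $M\ge3$ and numbers $\nu,\kappa$ with
$\cos(\pi/M)<\kappa<1/\nu<1$. Put
\[
e_j:=\Big(\cos\frac{\pi j}M,\sin\frac{\pi j}M\Big),\qquad
F(x):=\sum_{j=1}^Me^{i\nu e_j\cdot x},\qquad f_n(x):=F(nx).
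\]
Take a smooth function $0\le\chi\le1$ that equals $1$ for $|t|\le\cos(\pi/M)$ and
vanishes for $|t|\ge\kappa$.

If $\ga$ is inscribed in $\BB$, all its derivatives have length at most $1$. So for
each $\theta$ we have $\chi(e_j\cdot\ga'(\theta))\ne1$ for at most two indices $j$.
Hence $f_n\circ\ga$ is within $2$ of
$\sum_j\chi(e_j\cdot\ga')e^{in\nu e_j\cdot\ga}$. Let $|k|>n$. On the support of the
$j$th term, the derivative of $n\nu e_j\cdot\ga(\theta)-k\theta$ has modulus at
least $(1-\nu\kappa)|k|$. Two integrations by parts show that the $k$th Fourier
coefficient of the sum is $O(k^{-2})$, uniformly in $\ga$ and $n$. Thus
$\limsup_n\E_n(f_n,\BB)\le2$.

Let $P_n\in\PP_{n,2}$ be a best approximant to $f_n$, so that $|P_n|\le2M$ on $\BB$.
By \cite[Lemmas 2.2 and 2.5]{G}, a subsequence of $P_n(\cdot/n)$ converges locally
uniformly to an entire function $G$ of exponential type $\BB$ that is bounded on
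$\R^2$. The spectrum of $G$ lies in $\BB$ and $\nu>1$. So $G\bar F$ has mean value
$0$ over $\R^2$, while $|F|^2$ has mean value $M$. By the Cauchy--Schwarz
inequality, $M\le\sqrt M\,\|F-G\|_{L_\iy(\R^2)}$. It follows that
$\limsup_nE_n(f_n,\BB)\ge\sqrt M$, and $M$ is arbitrary.

(b) Let $f(x):=(x_1+ix_2)^N$. Restriction to the unit circle shows that
$E_{N-1}(f,\BB)=1$. In complex notation, every chord has the form
$\ga(\theta)=e^{i\phi}(\cos t+i\sin t\cos\theta)$. With $u:=|\sin t\sin\theta|$, we
have
\[
|(f\circ\ga)'|=Nu(1-u^2)^{(N-1)/2}\le\sqrt N.
\]
By Jackson's theorem, the error of approximation of degree $n$ is at most
$C\sqrt N/n$ on every chord, and hence on every segment. Take
$N=\lceil n^{3/2}\rceil$ and let $n\to\iy$.
\hfill$\Box$\vspace{.1in}

For the inverse theorem we need a Markov--Bernstein type inequality that is valid
up to the boundary.

\begin{lemma}\label{L4.1}
Let $0<p<\iy$, $A:=(2m+1)/p$, and $P\in\PP_{n,m}$. Put
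\[
P^*(x):=\max_{y\in\Om}|P(y)|(1+n\rho(x,y))^{-A}.
\]
Then $\|P^*\|_{L_p(\Om)}\le C\|P\|_{L_p(\Om)}$, and
\begin{equation}\label{E4.1}
|\Delta^r(P;x,y)|\le C(n\rho(x,y))^rP^*(x)\qquad\text{if }\rho(x,y)\le h.
\end{equation}
In particular, $w_r(P,t)_p\le C(nt)^r\|P\|_{L_p(\Om)}$ for $0<t\le1/n$.
\end{lemma}
\begin{proof}
Take $q$ from Lemma \ref{L2.3} (a), centered at $x$, with $t=h$. Then
$|Pq|\le CP^*(x)$ on $\Om$. By Lemmas \ref{L2.4} (c) and \ref{L2.5} (b), we have
$|Pq|\le CP^*(x)$ and $|q|\le C$ on the complex ball $\|w-x\|_x\le1$. Since
$q(x)=1$, Schwarz's lemma gives $|q|\ge1/2$ for $\|w-x\|_x\le1/C$. So
$|P|\le CP^*(x)$ there, and Cauchy's estimate yields
\[
|\partial_v^rP(x)|\le C\|v\|_x^rP^*(x),\qquad x\in\Om,\quad v\in\R^m.
\]
The triangle inequality for $\rho$ gives $P^*(u)\le(1+n\rho(x,u))^AP^*(x)$. If
$\rho(x,y)\le h$ and $u\in[x,y]$, then $\|y-x\|_u\le Cn\rho(x,y)$ by Lemma
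\ref{L2.4} (d). This proves \eqref{E4.1}.

Now let the maximum defining $P^*(x)$ be attained at $y$. Then $P^*(y)\le|P(y)|$. By
\eqref{E4.1} with $r=1$, we have $|P|\ge|P(y)|/2$ on $B(y,h/C)$. Using
\eqref{E2.1}, we obtain
\[
P^*(x)^p\le C\int_\Om\frac{|P(u)|^p\,du}{|B(u,h)|(1+n\rho(x,u))^{2m+1}}.
\]
It remains to integrate in $x$. By \eqref{E2.1},
$\int_\Om(1+n\rho(x,u))^{-2m-1}dx\le C|B(u,h)|$.
\end{proof}

\noindent
\emph{Proof of Theorem \ref{T1.5}.}
We begin with \eqref{E1.3}. For $1\le k\le r$, the map $y\mapsto x+k(y-x)/r$ sends
$B(x,t)$ into itself. Hence \eqref{E2.1} and Fubini's theorem give
$w_r(f,t)_p\le C\|f\|_{L_p(\Om)}$.

Let $P_k\in\PP_{k,m}$ be best approximants to $f$, and let $2^j\le n<2^{j+1}$. Write
\[
f=P_0+(P_1-P_0)+\sum_{i=1}^j(P_{2^i}-P_{2^{i-1}})+(f-P_{2^j}).
\]
The functional $w_r(\cdot,t)_p^{\tilde p}$ is subadditive. With
$E_k:=E_k(f,\Om)_p$, Lemma \ref{L4.1} gives
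\[
w_r(f,1/n)_p^{\tilde p}\le CE_{2^j}^{\tilde p}
+Cn^{-r\tilde p}\Big(E_0^{\tilde p}
+\sum_{i=1}^j2^{ir\tilde p}E_{2^{i-1}}^{\tilde p}\Big).
\]
Since $E_k$ is nonincreasing, \eqref{E1.3} follows.

To prove \eqref{E1.2}, we first show that for every convex body $K\subseteq\Om$,
\begin{equation}\label{E4.2}
E_{r-1}(f,K)_p^p\le\frac C{|K|}\int_K\int_K|\Delta^r(f;x,y)|^p\,dy\,dx.
\end{equation}
Let $x,\,x+v,\,y\in K$, and put $y_j:=x+v+j(y-x-v)/r$. Summing
$(-1)^{j+k}\binom rj\binom rkf(x+k(y_j-x)/r)$ over $0\le j,k\le r$ in the two
possible orders, we get
\[
\Delta^r(f;x,x+v)=\sum_{k=1}^r(-1)^k\binom rk
\Big[\Delta^r\Big(f;x+\frac krv,\,x+\frac kr(y-x)\Big)-\Delta^r(f;x,y_k)\Big].
\]
For fixed $v$, each pair of endpoints on the right lies in $K\times K$ and is an
affine function of $(x,y)$ with Jacobian $(k/r)^m$. We take $p$th powers, integrate
in $x$ and $y$, and apply Lemma \ref{L2.1} (a). This gives \eqref{E4.2}.

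Let $t:=1/(4n)$, and take $Y$ and $\phi_y$ from Lemma \ref{L2.3} (b) with
$\vep=1/(4r)$. The exponent $A$ will be chosen below. For $y\in Y$, let
$Q_y\in\PP_{r-1,m}$ be a best approximant to $f$ in $L_p(B_y)$, where
$B_y:=B(y,2t)$, and let $e_y$ be its error. The balls $B_y$ have bounded overlap,
and $B_y\subseteq B(x,1/n)\subseteq B(y,6t)$ for $x\in B_y$. So \eqref{E4.2} and
\eqref{E2.1} give
\begin{equation}\label{E4.3}
\sum_{y\in Y}e_y^p\le Cw_r(f,1/n)_p^p.
\end{equation}

Let $y,y'\in Y$ and $R=R(y,y'):=1+\rho(y,y')/t$. The closed balls $B(u,t)$,
$u\in Y$, cover the segment $[y,y']$. Hence there are distinct points
$y=u_0,\dots,u_k=y'$ of $Y\cap B(y',Rt)$ and points
$x_i\in B(u_i,t)\cap B(u_{i+1},t)$. We have $k\le CR^{2m}$ and
\[
B(x_i,t)\subseteq B_{u_i}\cap B_{u_{i+1}},\qquad B_{y'}\subseteq B(x_i,4Rt).
\]
By \eqref{E2.1}, John's theorem, and the equivalence of quasinorms on
$\PP_{r-1,m}$,
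\[
\|Q_{u_i}-Q_{u_{i+1}}\|_{L_p(B_{y'})}
\le CR^{2r+2m/p}\|Q_{u_i}-Q_{u_{i+1}}\|_{L_p(B(x_i,t))},
\]
and the last quasinorm is at most $C(e_{u_i}+e_{u_{i+1}})$. Summing along the
chain, we find $C_0=C_0(m,r,p)$ such that
\[
\|f-Q_y\|_{L_p(B_{y'})}^p\le CR^{C_0}\sum_{u\in Y\cap B(y',Rt)}e_u^p.
\]

The polynomial $P:=\sum_y\phi_yQ_y$ has degree at most
$\lfloor n/(2r)\rfloor+r-1\le n$. By Lemma \ref{L2.3} (b),
$|f-P|\le C\max_yR(y,y')^{-A}|f-Q_y|$ on $B_{y'}$. Therefore
\[
\|f-P\|_{L_p(\Om)}^p\le C\sum_{u\in Y}e_u^p
\sum_{y,y':\ u\in B(y',Rt)}R(y,y')^{C_0-Ap}.
\]
By Lemma \ref{L2.2}, for $\Lambda\ge1$ the inner sum contains at most
$C\Lambda^{4m}$ pairs with $R\le\Lambda$. So it is bounded if $Ap=C_0+4m+1$. Now
\eqref{E1.2} follows from \eqref{E4.3}.
\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{B} M. Baran, Siciak's extremal function of convex sets in $\CC^N$,
Ann. Polon. Math. 48 (1988), 275--280.

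\bibitem{BLM} D. Burns, N. Levenberg, S. Ma'u, Pluripotential theory for convex
bodies in $\R^N$, Math. Z. 250 (2005), 91--111.

\bibitem{BLMR} D. Burns, N. Levenberg, S. Ma'u, Sz. R\'ev\'esz, Monge--Amp\`ere
measures for convex bodies and Bernstein--Markov type inequalities,
Trans. Amer. Math. Soc. 362 (2010), 6325--6340.

\bibitem{DP1} F. Dai, A. Prymak, Polynomial approximation on $C^2$-domains,
Constr. Approx. (2024).

\bibitem{DP2} F. Dai, A. Prymak, Optimal polynomial meshes exist on any
multivariate convex domain, Found. Comput. Math. 24 (2024), 989--1018.

\bibitem{DX} F. Dai, Y. Xu, Moduli of smoothness and approximation on the unit
sphere and the unit ball, Adv. Math. 224 (2010), 1233--1310.

\bibitem{DL} S. Dekel, D. Leviatan, Whitney estimates for convex domains with
applications to multivariate piecewise polynomial approximation,
Found. Comput. Math. 4 (2004), 345--368.

\bibitem{DeL} R. A. DeVore, G. G. Lorentz, Constructive Approximation,
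Springer, Berlin, 1993.

\bibitem{DT} Z. Ditzian, V. Totik, Moduli of Smoothness, Springer, New York, 1987.

\bibitem{D} M. Dubiner, The theory of multi-dimensional polynomial approximation,
J. Anal. Math. 67 (1995), 39--116.

\bibitem{Dy} E. M. Dyn'kin, The pseudoanalytic extension,
J. Anal. Math. 60 (1993), 45--70.

\bibitem{G} M. I. Ganzburg, Sharp constants of approximation theory. III. Certain
polynomial inequalities of different metrics on convex sets, arXiv:1902.10215.

\bibitem{H1} L. H\"ormander, An Introduction to Complex Analysis in Several
Variables, 3rd ed., North-Holland, Amsterdam, 1990.

\bibitem{H2} L. H\"ormander, The Analysis of Linear Partial Differential
Operators I, Springer, Berlin, 1983.

\bibitem{HW} L. H\"ormander, J. Wermer, Uniform approximation on compact sets in
$\CC^n$, Math. Scand. 23 (1968), 5--21.

\bibitem{NS} D. J. Newman, H. S. Shapiro, Jackson's theorem in higher dimensions,
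in: On Approximation Theory, Birkh\"auser, Basel, 1964, 208--219.

\bibitem{S} Y. Sarantopoulos, Bounds on the derivatives of polynomials on Banach
spaces, Math. Proc. Cambridge Philos. Soc. 110 (1991), 307--312.

\bibitem{T1} V. Totik, Polynomial approximation on polytopes,
Mem. Amer. Math. Soc. 232 (2014), no. 1091.

\bibitem{T2} V. Totik, Polynomial approximation in several variables,
J. Approx. Theory 252 (2020), 105364.

\end{thebibliography}
\end{document}
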